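\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\W}{\mathsf W}\newcommand{\cc}{\mathsf c}
\newcommand{\bA}{\overline A}\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Out}{Out}\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Min}{Min}\DeclareMathOperator{\grad}{grad}\DeclareMathOperator{\rad}{rad}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title{Rigidity of the Artin groups of elliptic root systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Artin group of an elliptic root system is known to carry an outer action of a congruence subgroup of the modular group. We prove that, in rank at least two, it has essentially no other symmetry. Modulo the centre, every isomorphism between finite index subgroups of two such groups is induced by a real affine isomorphism of the root arrangements. This determines the automorphisms, the abstract commensurators and the commensurability classes for all elliptic root systems, reduced or not.
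\end{abstract}
\maketitle

\section*{Introduction}

Artin groups of finite type are the fundamental groups of the discriminant complements of simple singularities. The next class, that of simple elliptic singularities, led E. Looijenga \cite{Loo} and K. Saito \cite{Sai85,Sai90} to elliptic root systems and their invariant theory. H. van der Lek \cite{Lek} computed the corresponding fundamental groups, now called elliptic, or double affine, Artin groups. Recently A. Fialowski, K. Iohara and Y. Saito \cite{FIS} completed the classification of marked elliptic root systems, and proposed to study the Artin groups in this generality.

What sets these groups apart is their modular symmetry. It was found by I. Cherednik \cite{Che}, and B. Ion and S. Sahi \cite{IS} proved that a congruence subgroup always acts faithfully by outer automorphisms. One would like to know whether there are other symmetries, and how much of the root system the abstract group remembers.

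In type $A$ the group is essentially a braid group of the torus. There the answer follows from the work of Y. Kida \cite{Kid}, in the tradition of N. Ivanov's theorem on mapping class groups \cite{Iva}. This is the closest earlier result that we know. In general no surface is available, and even the recent results of B. Ion and E. Roller \cite{IR} on the centre and the word problem are limited to types $A$ and $C$.

In this article we answer both questions for all elliptic root systems $R$ of rank at least two. Let $\bA(R)$ be the Artin group divided by its canonical central subgroup $\Z$. Our main result (Theorem \ref{main}) is the following.
\begin{quote}\it
Every isomorphism between finite index subgroups of $\bA(R)$ and $\bA(R')$ is induced by a real affine map carrying the mirrors of $R$ onto those of $R'$.
\end{quote}
For example, the Artin group of type $E_8^{(1,1)}$ has outer automorphism group $PGL_2(\Z)$ (Corollary \ref{ADE}). In each rank $l\ge3$, the $40$ series of \cite{FIS} give exactly four groups $\bA(R)$, up to isomorphism and up to commensurability (Corollary \ref{BC}).

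The proof uses the action of $\bA(R)$ on the completed universal cover of the mirror complement. We need this space to be CAT(0). The required local statement is a conjecture of D. Allcock \cite{All}. As we know of no published proof, we prove it first, by showing that the Dunkl metrics of W. Couwenberg, G. Heckman and E. Looijenga \cite{CHL} shrink monotonically. The estimate behind this is modelled on a linearization of R. Hamilton's Harnack inequality \cite{Ham}. The use of homotopies through short paths follows B. Bowditch \cite{Bow}, and branched covers of such metrics were studied by D. Panov and A. Petrunin \cite{PP}. After that we follow Ivanov's general plan of recognizing geometric subgroups algebraically. Here these are abelian subgroups attached to the markings of $R$, and the meridians of the mirrors.

The article is organized as follows. Part 1 treats finite reflection groups, and only its conclusion, Theorem \ref{cat}, is used later. Part 2 describes the flats in the elliptic case. Part 3 contains the main theorem, its proof and its consequences.

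\part{Finite reflection arrangements}

In Section \ref{s1} we recall the Dunkl metrics. Section \ref{s2} proves an estimate for their variation, and Section \ref{s3} deduces the CAT(0) property.

\section{Dunkl metrics}\label{s1}

\subsection{General framework}
Let $\W$ be a finite real reflection group, acting on the complexification $V$ of a Euclidean space of dimension $n$. For a mirror $H=\ker\alpha_H$, let $p_H$ be the orthogonal projection onto $H^\perp$. Set
\[\delta=\prod_H\alpha_H,\quad V^\circ=\{\delta\neq0\},\quad
\Omega(v,v')=\sum_H\frac{\alpha_H(v)}{\alpha_H}\,p_H(v'),\quad \nabla^s=d-s\Omega .\]
Unless stated otherwise, $\W$ is irreducible with Coxeter number $h$. Put $s_0=2/h$ and $\kappa=1-s/s_0$. The Euler field $E$ satisfies $\nabla^sE=\kappa\,\mathrm{id}$.

\begin{thm}[{\cite[\S\S2--3]{CHL}}]\label{chl}
The connection $\nabla^s$ is flat and torsion free. For $0\le s<s_0$, its monodromy on $V^\circ/\W$ is irreducible and non-trivial. For $n\ge2$ there are $\W$-invariant parallel Hermitian forms $g_s$, real analytic in $s$, such that $g_s>0$ for $0\le s<s_0$, the form $g_{s_0}\geq 0$ has kernel $\C E$, and $g_s(E,E)<0$ for $s$ slightly larger than $s_0$.
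\end{thm}

For $n=1$ we take $g_s=|d\zeta|^2$ with $\zeta=\alpha^{1-s}$. For $s<s_0$, the space $V$ is a metric cone, flat on $V^\circ$, with position vector $w=E/\kappa$ and squared radius $K=|w|^2$.

Let $n\ge2$. The function $k_s=g_s(E,E)/\kappa$ is analytic at $s_0$, and $\partial k_s=g_s(\cdot,E)$. So $k_{s_0}$ is a constant. It is not zero. Otherwise $g_s(E,E)/\kappa^2$ would be analytic at $s_0$ and would vanish there, by the change of sign, although its Levi form is $g_{s_0}\ne0$. We normalize $k_{s_0}=1$. Then $\phi=K-1/\kappa$ is a potential of $g_s$ which is analytic up to $s_0$.

\subsection{Local structure}
Let $x\neq0$. Its stabilizer $\W_x$ is a product of irreducible groups $\W_j$ $(j\ge1)$ with Coxeter numbers $h_j<h$. Write $V=V_0\oplus\bigoplus V_j$, where $V_0$ is the fixed space. An index $j$ denotes the objects attached to $\W_j$.

\begin{lemma}\label{local}
There are $\W_x$-equivariant holomorphic coordinates $(y_0,y_1,\dots)$ at $x$, depending smoothly on $s\in[0,s_0]$, in which $\nabla^s$ is the connection $\nabla^x$ attached to $\W_x$. In these coordinates
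\[g_s=g'_s\oplus\bigoplus c_jg_{j,s},\qquad E=E_0(y_0)+\kappa\sum w_j,\qquad \phi=\phi'(y_0)+\sum c_jK_j ,\]
where $g'_s$ is a constant form on $V_0$ and $c_j=c_j(s)>0$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the Euler field centred at $x$, and let $T=s\sum_{H\ni x}p_H$. The eigenvalues of $T$ lie in $[0,1)$, so $k-T$ and $k-\mathrm{ad}\,T$ are invertible for $k\ge1$. Hence there is a unique holomorphic matrix $G$ with $G(x)=1$ such that the connection form $\omega$ of $G^{-1}\nabla^sG$ satisfies $\omega(\mathcal E)=-T$. Flatness gives $L_{\mathcal E}\omega=[T,\omega]$. This kills all terms of positive degree, so $G^{-1}\nabla^sG=\nabla^x$.

As $\nabla^s$ is torsion free, the vector valued $1$-form $\theta=G^{-1}$ is $\nabla^x$-closed. So $\theta=\nabla^x\eta$, where $\eta=\sum_{k\geq 1}(k-T)^{-1}\theta_k(\mathcal E)$ and $\theta_k$ is the part of degree $k$. The field $\xi=G(1-T)\eta$ has linear part $\mathcal E$. It preserves $\nabla^s$, since $\nabla^s\xi$ is parallel. In Poincar\'e's linearizing coordinates for $\xi$, the connection is homogeneous, and so equals its leading part $\nabla^x$. Each step is canonical and holomorphic in $s$.

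The formula for $g_s$ follows from Schur's lemma. The $V_j$-components of $E-\kappa\sum w_j$ are parallel and invariant, hence zero. Finally $\partial\phi=g_s(\cdot,E)/\kappa$.
\end{proof}

By induction on $n$, the $\varepsilon$-neighbourhood of the mirrors has locally volume $O(\varepsilon^2)$, so the mirrors have capacity zero. We call a point \textbf{simple} if it lies on exactly one mirror. Near such a point, $\zeta$ denotes the flat normal coordinate. Below, norms and derivatives are those of $g_s$, and bounds are uniform for $s$ in compact subsets of $[0,s_0)$.

\begin{lemma}\label{inv}
{\rm(1)} An invariant holomorphic function or vector field defined near $0$ is bounded near $0$, together with its first two derivatives. The same holds on the products in Lemma \ref{local}, with any fixed metric on $V_0$.

{\rm(2)} If an invariant vector field $Z$ on $V^\circ$ satisfies $|Z|+|\nabla Z|\le1$ near $0$, then $|Z\log|\delta||\le C$ near $0$.
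\end{lemma}

\begin{proof}
(1) Near a simple point, invariant functions are holomorphic in $y_0$ and $\zeta^\nu$, where $\nu=2/(1-s)\ge2$. Invariant fields are combinations of $\partial_{y_0}$ and $\zeta\partial_\zeta$ with such coefficients. So the norms in question are bounded there. They are plurisubharmonic on $V^\circ$. Apply the maximum principle on discs which meet the mirrors only in simple points and have their boundaries in a fixed compact subset of $V^\circ$.

(2) The monodromy has no fixed vector, so $|Z|\le C\sup|\nabla Z|$ on the shell $\frac12\le K\le2$. Near each point of $\{K=1\}$, use Lemma \ref{local}, part (1) and induction on $n$. This gives $|Z\log|\delta||\le C\sup|\nabla Z|$ on $\{K=1\}$, and this inequality is scale invariant.
\end{proof}

Let $\Phi=-\partial K/\partial s$ and $\cc=h/(2\kappa)$. Subscripts $v,\bar v$ denote holomorphic and antiholomorphic derivatives in flat coordinates, and $\Delta=\sum\partial_i\db_i$. Put $L=\Delta\Phi$.

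\begin{lemma}\label{phi}
{\rm(1)} One has $\Phi_{vv}=\Phi_{vv\bar w}$, $\partial^2\db^2\Phi=0$, $L=\log|\delta|^2+\mathrm{const}$, and
$\Phi(tw)=|t|^2(\Phi(w)+\cc K(w)\log|t|^2)$.

{\rm(2)} Near $x\ne0$, one has $\Phi=\sum c_j\Phi_j+\Phi'$. For a fixed metric on $V_0$, the first two derivatives of $\Phi'$ are bounded, uniformly up to $s_0$.

{\rm(3)} Near $0$, one has $|\Phi|+|\nabla\Phi|\le C$ and $|\partial\db\Phi|+|(\grad\Phi)L|\le C(1+|L|)$.
\end{lemma}

\begin{proof}
(1) Differentiating $\nabla^s\partial K=0$ in $s$ gives $\Phi_{vv'}=g_s(\Omega(v,v'),w)$. The first three formulas follow, since $\Omega$ is holomorphic and $\operatorname{tr}\Omega(v,\cdot)=\partial_v\log\delta$. The last is the derivative of $K(\lambda z)=|\lambda|^{2\kappa}K(z)$.

(2) Let $F$ be the $s$-derivative of the coordinates in Lemma \ref{local}. It is an invariant holomorphic vector field. Up to a constant, $-\Phi'=\dot\phi'+\sum\dot c_jK_j+2\operatorname{Re}F\phi$, where $F\phi=F_0\phi'+\sum c_j\,g_{j,s}(F_j,w_j)$. Apply Lemma \ref{inv} (1).

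(3) On $\{K=1\}$ this follows from (2), Lemma \ref{inv} and induction. Now use the homogeneity in (1).
\end{proof}

\section{An estimate for the variation}\label{s2}

Throughout this section, $n\ge2$ and $0<s<s_0$.

\begin{prop}\label{key}
For every tangent vector $v$ of $V^\circ$, one has $|\Phi_{vv}|\le\cc\,|v|^2$.
\end{prop}

\subsection{Preliminaries}

\begin{lemma}\label{remov}
Let $U\subset V$ be open, and let $\tau\ge0$ be subharmonic on $U\cap V^\circ$ and in $L^2_{\rm loc}(U)$. Assume that near each simple point, $\tau$ is at most the sum of a constant and an $H^1$ function. Then $\tau$ is locally bounded on $U$.
\end{lemma}

\begin{proof}
We show that near any point $x$, the function $\tau$ is bounded by a constant times its integral over a neighbourhood. We use induction on the codimension $k$ of $V_0$, the case $k=0$ being the mean value inequality. Let $r$ be the distance to $V_0$, and let $\eta\ge0$ be a test function depending smoothly on $(y_0,r^2)$.

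By induction $\tau$ is locally bounded where $r>0$. As the mirrors have capacity zero, $\int\tau\Delta\eta\ge0$ if $\eta$ is supported there. For general $\eta$, multiply it by a cut-off function of $\log r/\log\varepsilon$ which changes on $\varepsilon^2\le r\le\varepsilon$. This creates an error $O(r^{-2}|\log\varepsilon|^{-a})$ in the Laplacian, with $a=2$ for $k=1$ and $a=1$ for $k\geq2$. For $k\ge2$, the error tends to $0$ in $L^2$. For $k=1$, its pairing with $\tau$ tends to $0$, because $\tau/(r\log r)\in L^2$ by Hardy's inequality. So $\int\tau\Delta\eta\ge0$ always.

Hence the means of $\tau$ over balls centred on $V_0$ increase with the radius. At a point at distance $r$ from $V_0$, the induction hypothesis, rescaled by $r$, bounds $\tau$ by a constant times such a mean of radius $3r$.
\end{proof}

We call a smooth tensor on $V^\circ$ \textbf{tempered} if its $L^2$ norm on $\{K<\rho^2\}$ is finite and grows at most polynomially in $\rho$.

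\begin{lemma}\label{temp}
Let $\Delta\sigma=G_0+\nabla^*G_1$, where $\sigma,G_0,G_1$ are tempered and $\sigma$ is bounded near simple points. Then $\nabla\sigma$ is tempered.
\end{lemma}

\begin{proof}
On $B=\{K<1\}\cap V^\circ$, let $\sigma_0\in H^1_0(B)$ be the Lax--Milgram solution of the same equation. By Lemma \ref{remov}, the harmonic tensor $\sigma-\sigma_0$ is locally bounded on $\{K<1\}$. So Caccioppoli's inequality applies to it across the mirrors. This bounds the $L^2$ norm of $\nabla\sigma$ on $\frac12B$ by those of $\sigma,G_0,G_1$ on $B$. Now rescale.
\end{proof}

Near a simple point, we call an invariant function $f$ \textbf{tame} if all $\Delta^kf$ $(k\ge0)$ are locally bounded.

\begin{lemma}\label{tame}
If $f$ is tame, then $\partial^p\db^qf$ is locally bounded for $p,q\le2$.
\end{lemma}

\begin{proof}
The maximum principle holds for bounded functions. So the reflection argument of \cite[\S3.4]{GT} bounds the derivatives of $f$ along $V_0$ by $\sup|f|+\sup|\Delta f|$. Hence tame functions are stable under these derivatives, and under $\partial_\zeta\db_\zeta$. It remains to bound $\partial_\zeta f$ and $\partial_\zeta^2f$. In the variable $z=\zeta^\nu$ one has $f_{z\bar z}=O(|z|^{2/\nu-2})$, with $0<2/\nu<1$. The Newton potential gives $f-f|_{z=0}=O(|z|^{2/\nu})=O(|\zeta|^2)$. Interior estimates on discs of radius comparable to $|\zeta|$ finish the proof.
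\end{proof}

\subsection{Proof of Proposition \ref{key}}
{\bf Step 1}. Solve $\Delta\chi=\chi-\Phi$ with zero boundary values on an exhaustion of $V^\circ$ by $\W\times U(1)$-invariant domains. For large $a$ and $C$, the function $C(a+K)^2$ is a barrier. In the limit we get an invariant solution with $|\chi|\le C(a+K)^2$. Put
\[u=\chi-\Phi-L,\qquad \sigma=\partial\db\chi,\qquad \mathcal R=\partial^2\db^2u=\partial^2\db^2\chi .\]
Then $\Delta u=u$ and $\Delta\mathcal R=\mathcal R$.

{\bf Step 2}. Work near a simple point, and put $e=1/(1-s)$. The function $\Phi-e|\zeta|^2\log|\zeta|^2$ is tame, since it is bounded and its Laplacian is bounded and harmonic. The equation $\Delta u_0=u_0$ has the Bessel solution
\[u_0=-e\log|\zeta|^2\sum_{k\ge0}\frac{|\zeta|^{2k}}{k!^2}+(\text{power series in }|\zeta|^2).\]
The difference $u-u_0$ is a bounded solution, hence tame. So $\chi$ is the sum of a tame function and the logarithmic terms with $k\ge2$. By Lemma \ref{tame}, the tensors $\chi,\nabla\chi,\sigma,\partial\sigma$ are bounded, and
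\begin{equation}\label{wall}
\mathcal R=-e\log|\zeta|^2\,d\zeta^2\otimes d\bar\zeta^2+O(1).
\end{equation}

{\bf Step 3}. By Lemma \ref{phi}, $\Phi$ and $\partial\db\Phi$ are tempered. Applying Lemma \ref{temp} to $\chi,\nabla\chi,\sigma,\partial\sigma$ in turn, we see that $\mathcal R$ is tempered.

Let $\tau$ be the distance from $\mathcal R$ to the closed convex cone generated by the tensors $\ell^2\otimes\bar\ell^2$, where $\ell$ is a linear form. Locally $\tau$ is a supremum of parallel linear functions of $\mathcal R$, so $\Delta\tau\ge\tau$. By \eqref{wall} and Lemma \ref{remov}, $\tau$ is locally bounded on $V$. For $a\gg N\gg0$, the function $\eta=(a+K)^{-N}$ satisfies $\Delta\eta\le\eta/2$. Testing against it gives $\tau=0$. Therefore
\begin{equation}\label{pos}
|\mathcal R_{vv\bar x\bar x}|\le\mathcal R_{vx\bar v\bar x}\qquad\text{for all vectors }v,x .
\end{equation}

{\bf Step 4}. Along a ray $x=\sqrt\lambda\,w$ in $V^\circ$, with $v$ parallel, put $P=u_{vv\bar x}(x)$ and $Q=-u_{v\bar v\bar x}(x)$. Let $D=\sum x_i\partial_i$, so that $2\lambda\partial_\lambda=D+\bar D$. By $U(1)$-invariance, $(D-\bar D)P=-2P$ and $(D-\bar D)Q=0$. Hence
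\[\lambda P'=(\bar D-1)\bar Du_{vv}=\mathcal R_{vv\bar x\bar x},\qquad \lambda Q'=-D\bar Du_{v\bar v}=-\mathcal R_{vx\bar v\bar x}.\]
On a flat ball about $x$ of radius comparable to $\sqrt\lambda$, the function $u$ is polynomially bounded and $\Delta u=u$. So $P$ and $Q$ tend to $0$ as $\lambda\to\infty$. By \eqref{pos} we get $|P|\le Q$. By Lemma \ref{phi} (1), this says
\begin{equation}\label{almost}
|\Phi_{vv}-\chi_{vv\bar x}(x)|\le\cc|v|^2-\chi_{v\bar v\bar x}(x),
\end{equation}
and $\Phi_{vv}$ is constant along the ray.

{\bf Step 5}. We have $\Delta\sigma=\sigma-\partial\db\Phi$, and $L$ is bounded above near $0$. By Lemma \ref{phi} (3), the function $|\sigma|-C\Phi+C'(K+1)$ is non-negative and subharmonic near $0$, for suitable constants. So $\sigma$ is bounded near $0$, by Lemma \ref{remov}. Consequently some function $|\sigma|^2-C\Phi+C'K$ is bounded near $0$ and has Laplacian at least a positive multiple of $|\nabla\sigma|^2$. Testing against the radial Green function shows that $|\nabla\sigma|^2K^{1-n}$ is integrable near $0$. Thus $\liminf_{x\to0}|x||\nabla\sigma|=0$ on almost every ray. Now \eqref{almost} proves the proposition.\qed

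\section{The curvature theorem}\label{s3}

\subsection{Shrinking the link}
Let $\mathbb S=V^\circ/\R_{>0}$, with the metric $\gamma_s$ of the hypersurface $\{K=1\}$.

\begin{prop}\label{shrink}
Let $n\ge2$. There is an isotopy $f_s$ $(0\le s\le s_0)$ of $\mathbb S$ such that $\gamma'_s=f_s^*\gamma_s$ satisfies
$-2\cc\,\gamma'_s\le\partial_s\gamma'_s\le0$
and tends to $0$ on compact sets as $s\to s_0$.
\end{prop}

\begin{proof}
Let $Y=\frac14\grad\Phi$. Along its flow,
\[\frac d{ds}|v|^2=-\Phi_{v\bar v}+\tfrac12\operatorname{Hess}\Phi(v,v)=\operatorname{Re}\Phi_{vv},\qquad \frac d{ds}K=-\Phi+YK=\cc K .\]
So the inequalities follow from Proposition \ref{key}. Also $g_s/K=\kappa g_s/k_s$ tends to $0$ on compact sets. It remains to see that $Y$ induces a flow on $\mathbb S$ which exists up to $s_0$.

Since $\Phi$ is $U(1)$-invariant, the part of $Y$ orthogonal to $\C E$ is $Y'=Y-aw$ with $a$ real. Explicitly, $a=\kappa(\cc\phi-\dot\phi)/(2k_s)$, which stays bounded as $s\to s_0$. The field $Y'$ is invariant under dilations. It is determined by $\partial\phi(Y')=0$ and by its scalar products, which are given by $\frac14d\Phi-\frac a2d\phi$. As $g_s+|\partial\phi|^2$ is positive definite up to $s_0$, the field $Y'$ is smooth up to $s_0$.

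Now work near a point $x\ne0$. By Lemmas \ref{inv} and \ref{phi}, the components $Y'_j=Y_j-aw_j$ are bounded, and $|Y_j'L_j|\le C(1+|L_j|)$, uniformly up to $s_0$. The component in $V_0$ is then bounded too, since $g'_s+|\partial\phi'|^2$ is positive definite. Let $N=\sum|p_i|^2$, where the $p_i$ are invariant forms of one degree with no common zero except $0$. Choose $c$ so that $\ell=\log|\delta|^2-c\log N$ has degree zero. Then $\ell$ is proper on $\mathbb S$, and the local bounds give $|Y'\ell|\le C(1+|\ell|)$. So the flow is complete on $[0,s_0]$.
\end{proof}

\subsection{The completed universal cover}
Let $X_s$ be the metric completion of the universal cover of $(V^\circ,g_s)$. An \textbf{open stratum} of $X_s$ is a connected component of the set of points lying over a prescribed set of mirrors and no others. A \textbf{stratum} is the closure of an open stratum.

\begin{thm}\label{cat}
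For $0\le s<s_0$, the space $X_s$ is {\rm CAT(0)}, and the fixed set of any deck transformation is a stratum.
\end{thm}

Both assertions pass to products. So for $s=0$ they hold for every finite real reflection group.

\begin{proof}
For $n=1$, the space is the cone over $\R$. Let $n\ge2$. The local fundamental groups inject into $\pi_1(V^\circ)$, as one sees by forgetting the other mirrors. By Lemma \ref{local} and induction, $X_s$ is locally CAT(0) away from its apex. By Proposition \ref{shrink}, we may regard the $X_s$ as one cone, with the decreasing metrics $dr^2+r^2\gamma'_s$. On compact intervals of $s$, these are $(1+C|s-s'|)$-bi-Lipschitz to each other.

Call a path $c$ from $p$ to $q$ \emph{short} if its length is less than $|p|+|q|$. Local geodesics from $p$ vary continuously and uniquely with their end point, with a $1$-Lipschitz length \cite[II.4.3]{BH}. Let the end point run along $c$. By shortness, these geodesics stay at a definite distance from the apex. So the deformation continues to the end, as in the Cartan--Hadamard theorem, and gives a local geodesic $\bar c$. The path $c$ is homotopic to $\bar c$ through paths not longer than $c$. Moreover $\bar c$ is unchanged by uniformly small perturbations of $c$, hence by homotopies through short paths, and $\bar c=c$ if $c$ is a local geodesic.

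\smallskip\noindent{\bf Claim}. \emph{Any two short paths $c_0,c_1$ from $p$ to $q$ satisfy $\bar c_0=\bar c_1$.}

After perturbing the end points and the paths, we may assume that the paths are smooth and avoid the mirrors. Let $\ell<|p|+|q|$ exceed both lengths. Choose a smooth homotopy between them which avoids the mirrors and interpolates $r$ linearly. Since $\gamma'_{s'}\to0$, it consists of short paths for $s'$ near $s_0$. So $\bar c_0=\bar c_1$ for such $s'$.

Suppose that this equality holds for some $s'>s$. Then $c_0$ and $c_1$ are homotopic through paths of $s'$-length at most $\ell$. These remain short for the parameters in $[s'-\varepsilon,s']$, where $\varepsilon>0$ is uniform on compact intervals. In finitely many steps we reach $s$. This proves the claim.

\smallskip
So two points of the link at distance less than $\pi$ are joined by a unique geodesic, which depends continuously on them. The link is locally CAT(1), hence CAT(1) by \cite[II.4.9]{BH}. Therefore $X_s$ is CAT(0).

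Finally, let $g$ be a deck transformation. Any two points of the link fixed by $g$ are at distance less than $\pi$ for $s'$ near $s_0$, and then $g$ fixes the geodesic joining them. So the fixed set in the link is connected or empty. By induction it is locally a single stratum. Hence the fixed set of $g$ is a stratum.
\end{proof}

\part{Elliptic arrangements}

Section \ref{s4} introduces the groups and the space on which they act. Section \ref{s5} describes its flats, and Section \ref{s6} treats the flats attached to markings.

\section{Elliptic Artin groups}\label{s4}

\subsection{Definitions}
Let $R$ be an elliptic root system belonging to $(F_R,I)$, where $I$ has signature $(l,2,0)$ and $l\ge2$ (see \cite{Sai85,FIS}). It need not be reduced. Let $(b,a)$ be an integral basis of $\rad(I)$, and set
\[\E=\{z\in\operatorname{Hom}_\R(F_R,\C)\mid z(a)=1,\ z(b)=\sqrt{-1}\}.\]
This is an affine space over the Hermitian space $V=V_\R\otimes\C$, where $V_\R=(F_R/\rad I)^*$. Each root $\alpha$ defines a \textbf{mirror} $z(\alpha)=0$. Let $M$ be the complement of the mirrors. The Weyl group $W(R)$ acts on $\E$, and its translations form a lattice of rank $2l$.

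Let $\bA(R)$ be the group of all lifts of elements of $W(R)$ to the universal cover $\widetilde M$. The \textbf{elliptic Artin group} $A(R)$ is its central extension by $\Z$ induced by K. Saito's hyperbolic extension of $W(R)$. Let $P\subset\bA(R)$ be the finite index subgroup of lifts of translations, and let $t:P\to V$ be the translation part.

Let $X$ be the completion of $\widetilde M$, with its projection $\pi:X\to\E$. Strata are defined as before. A \textbf{wall} is a stratum of complex codimension one.

For a subspace $V_1\subset V$ defined over $\R$, the mirrors parallel to $V_1$ form an arrangement in $\E/V_1$. It gives a space $X(V_1)$ and an equivariant $1$-Lipschitz map $X\to X(V_1)$. A \textbf{direction} $\beta$ is a root of $R/\rad I$ up to scalars, and $\beta^\vee$ is a normal vector of $\ker\beta$. For $V_1=\ker\beta$ we write the map as $\tilde\beta:X\to X_\beta$. Here $X_\beta$ is the completed universal cover of a periodically punctured plane. We obtain a surjection $\rho_\beta$ from $P$ onto the fundamental group of a punctured torus. This is a non-abelian free group, and $\beta\circ t$ factors through $\rho_\beta$.

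\subsection{First properties}
At each point, the mirrors are those of a finite real reflection group, and the local fundamental group injects. By Theorem \ref{cat} and the Cartan--Hadamard theorem, $X$ and all $X(V_1)$ are CAT(0). Fixed sets are convex, so \emph{the fixed set of an elliptic element of $P$ is a stratum}.

The \textbf{twist} $z_S\in P$ of a stratum $S\ne X$ is the rotation of its normal space through $2\pi$. Its fixed set is $S$, so $S$ is convex. An element of $P$ commutes with a non-zero power of $z_S$ if and only if it preserves $S$. The twist of a wall $H$ is its \textbf{meridian} $\mu_H$. It generates the pointwise stabilizer of $H$ in $P$. The rotation through $\pi$ is an element $\sigma_H\in\bA(R)$ which covers a reflection and commutes with the stabilizer of $H$ in $P$.

The space $X$ is a Euclidean complex with finitely many shapes. By \cite{Bri}, all elements are semisimple and their translation lengths form a discrete set. By a \textbf{lattice} we shall mean a subgroup $\Lambda\cong\Z^k$ of $P$ with no elliptic element except $1$. By \cite[II.7.20]{BH}, its minimal set $\Min\Lambda=\R^k\times Z$ is the union of parallel flats on which it acts by translations. We call these the \textbf{flats of $\Lambda$}. Every non-empty closed convex $\Lambda$-invariant set contains one.

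\section{Flats}\label{s5}

\subsection{Cells}
The space $X$ is locally a cone at every point, and so is any convex Euclidean polyhedron $F\subset X$. Hence $F$ has a locally finite triangulation in which each open cell lies in an open stratum and is mapped affinely by $\pi$. We call $F$ \textbf{straight} if $\pi$ is affine on all of $F$. A flat parallel to a straight flat of $\Lambda$, and invariant under $\Lambda$, is straight, since each $\lambda\in\Lambda$ has translation length $|t(\lambda)|$.

Near a cell of codimension one, $X$ is the product of an open stratum and a cone. The first projection of $F$ is affine, and the second has rank at most one on either side. So the K\"ahler form pulls back to a constant form on $F$. If this form vanishes, we call $F$ \textbf{Lagrangian}. Where $F$ crosses a wall along a cell of codimension one, it turns about the wall through an angle at least $\pi$. We say that it \textbf{bends} there if the angle exceeds $\pi$. By the flat strip theorem, a line in $X_\beta$ has a distinct parallel only if it turns through $\pi$, on the same side, at all punctures on it.

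\begin{lemma}\label{real}
The cells of a flat $F\cong\R^k$ are totally real. In particular, a $j$-dimensional cell lies in no stratum of complex dimension less than $j$.
\end{lemma}

\begin{proof}
Let $N$ be the largest complex subspace tangent to a top cell, and let $\Sigma$ be a face of codimension one of this cell. An equation of a mirror containing $\pi\Sigma$ has real rank at most one on the cell, so it vanishes on $N$. Hence either $N$ is tangent to $\Sigma$, or the cell lies in the stratum of $\Sigma$, in which case $\pi$ is affine across $\Sigma$. So $N$ and $d\pi|_N$ are the same for all cells. If $N\ne0$, some $\beta\pi$ maps a plane in $F$ affinely onto $\C$. Such a map cannot lift to $X_\beta$.
\end{proof}

\subsection{Rank $2$ cases}
Consider the cone $X_0$ of Part 1 for a dihedral group with $m\ge3$ mirrors. A half-plane in $X_0$ is \textbf{standard} if it is a limit, as $\varepsilon\to+0$, of lifts of
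\[\omega\big(\{x\in V_\R\mid\beta(x)>0\}+\sqrt{-1}\,\varepsilon y\big).\]
Here $|\omega|=1$, $\beta$ is a root, and $0\ne y\in V_\R\cap\ker\beta$. A standard half-plane is straight and does not bend. The next lemma is a complex form of J. Crisp's description of the shortest cycles in rank two \cite{Cri}.

\begin{lemma}\label{dih}
{\rm(1)} A Lagrangian half-plane, bounded by a line which passes through the apex and lies in a wall, is standard.

{\rm(2)} A Lagrangian plane through the apex is the union of two standard half-planes with the same boundary, and hence with the same $\omega$ and $y$.
\end{lemma}

\begin{proof}
Divide the link by the lifted scalar action of $U(1)$. The quotient $B$ is the completed universal cover of a sphere of curvature $4$ with $m$ equally spaced punctures on the equator. It consists of hemispheres, with $m$ edges of length $\pi/m$, glued in the pattern of a tree. Its vertices are the walls. The link of a Lagrangian cone is horizontal, so it projects to a local geodesic of the same length in $B$.

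We claim that a non-constant geodesic loop $c$ in $B$ of length at most $\pi$ is the boundary of a hemisphere. A geodesic inside a hemisphere either runs along the boundary, or is part of a half circle through the interior with antipodal ends. So the claim is clear if $c$ lies in one hemisphere. Otherwise take a minimal subtree containing $c$. It has a leaf $T$, attached along an edge $e$, such that the base point is not in $T\setminus e$. Some arc of $c$ in $T\setminus e$ has both ends on $e$. As $e$ contains no antipodal pair, this arc is $\partial T\setminus e$. The rest of $c$ has length at most $\pi/m$, so it is $e$. The claim follows, and with it (1).

In (2), the link projects to a closed geodesic of length $2\pi$. If it were simple, it would bound a positive area, and its horizontal lift would not close up. So it splits into two loops. By the claim, both are boundaries of hemispheres, and we may take them to be based at a vertex. Apply (1).
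\end{proof}

\subsection{Lattices of rank $l$ and $l-1$}

\begin{prop}\label{top}
Let $F$ be a flat of a lattice $\Lambda$ of rank $l$. Then $F$ is Lagrangian, and it bends along a family of complete hyperplanes, each contained in a wall. If $\Sigma$ is one of them and its wall has direction $\gamma$, then $\tilde\gamma|_F$ factors through an isometric embedding of the line $F/\Sigma$ into $X_\gamma$.
\end{prop}

\begin{proof}
The K\"ahler form is proportional to the sum of the pull-backs of the area form of $\C$ by the unit forms $\beta$. Each $\rho_\beta(\Lambda)$ is cyclic, so this form vanishes on $t(\Lambda)$. Its constant pull-back has no periods on $F/\Lambda$, so $F$ is Lagrangian.

By Lemma \ref{real}, a cell of codimension two lies in an open stratum of codimension at most two. If the local group has type $A_1$ or $A_1\times A_1$, then $F$ is locally the orthogonal product of a Euclidean space and lines in the rank one factors. If it is irreducible of rank two, then $F$ is locally the product of the cell and a plane as in Lemma \ref{dih} (2). In each case, bending continues through the cell inside the same wall, and two bending hyperplanes can only meet orthogonally.

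Let $e$ be normal to $\Sigma$. Next to $\Sigma$, we have $d\pi(e)\in\C\gamma^\vee$ and $d\pi(e^\perp)\subset\ker\gamma$. Crossing a bending hyperplane with normal $e'$ multiplies $d\pi(e')$ by a unit complex number, and does not change $d\pi$ on $e'^\perp$. So both conditions hold on all of $F$. The induced path in $X_\gamma$ is a local geodesic, hence a geodesic.
\end{proof}

\begin{prop}\label{corank}
Suppose that a lattice $\Lambda$ of rank $l-1$ preserves a wall $H$ of direction $\beta$. Then $\beta\pi$ is constant on every flat $F_1$ of $\Lambda$.
\end{prop}

\begin{proof}
We may assume $F_1\not\subset H$. Its nearest point projection is a flat $F_0\subset H$ of $\Lambda$. The two flats bound a Euclidean slab orthogonal to $H$.

By Lemma \ref{real}, a cell of codimension one in $F_0$ lies in an open stratum of codimension at most two. Suppose that the local group is irreducible of rank two. Then the slab projects to a half-plane in the transversal cone, which is Lagrangian because it is orthogonal to $H$. By Lemma \ref{dih} (1), $\pi$ is affine across the cell. At every other such cell, any further mirror is orthogonal to $\beta$, and so belongs to the arrangement of $X^\perp=X(\C\beta^\vee)$.

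Therefore generic lines of $F_0$ map to local geodesics of $X^\perp$, and $F_0$ embeds isometrically in $X^\perp$. So each $\lambda\in\Lambda$ has the same translation length in $X$ and in $X^\perp$. The squared speed of a path in $X$ is the sum of its squared speeds in $X^\perp$ and $X_\beta$. Hence $\beta\pi$ is constant on every axis of $\lambda$.
\end{proof}

\section{Markings and prisms}\label{s6}

A marking of $R$ is a rational line $G\subset\rad(I)$. It corresponds to the line $z(G)=\R\omega\subset\C$, where $|\omega|=1$. Choose an origin, and write the points of $\E$ as $\omega(x+\sqrt{-1}\,y)$ with $x,y\in V_\R$. The coordinate $y$ maps the mirrors onto the hyperplanes of the affine root system $R/G$. The mirrors over one hyperplane form a \textbf{row}. They are equally spaced, since their reflections permute them.

A \textbf{prism} $\Pi\subset\widetilde M$ is a connected component of the set lying over an open alcove $\mathfrak a$ of $R/G$. Thus $\overline\Pi\cong V_\R\times\overline{\mathfrak a}$, and its image in each $X_\gamma$ is contained in a closed strip between two rows. Let $h_i=\{\alpha_i(y)=n_i\}$ $(0\le i\le l)$ be the hyperplanes bounding $\mathfrak a$. Any $l$ of the forms $\alpha_i$ are linearly independent.

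Along its $i$-th facet, $\overline\Pi$ touches one wall for each mirror in the row over $h_i$. We call these walls \textbf{adjacent} to $\Pi$. Through the gap between two consecutive ones, we reach a \textbf{neighbour} of $\Pi$. Any two prisms of one marking are joined by a chain of neighbours. Every wall is adjacent to a prism of every marking.

Fix a finite index subgroup $\Gamma\subset P$. The stabilizer $\Lambda_\Pi$ of $\Pi$ in $\Gamma$ is a lattice of rank $l$ with straight flats, and $t$ embeds it in $\omega V_\R$. Its \textbf{facet lattices} are the subgroups $\Lambda_i=\ker(\alpha_i\circ t)$. The lattice $\Lambda_i$ preserves all adjacent walls and all neighbours at the $i$-th facet.

\begin{lemma}\label{prism}
{\rm(1)} $\Min\Lambda_\Pi=\overline\Pi$. So $\Lambda_\Pi$ determines $\Pi$, and is its own centralizer in $\Gamma$.

{\rm(2)} Suppose that a subgroup $\Lambda\subset\Lambda_\Pi$ of rank $l-1$ preserves a wall $H$. Then, for some $i$, we have $\Lambda\subset\Lambda_i$ and $H$ lies over $h_i$.

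{\rm(3)} A $\Lambda_i$-invariant wall or prism is determined by its puncture or strip in $X_{\alpha_i}$.
\end{lemma}

\begin{proof}
Let $\Lambda\subset\Lambda_\Pi$ and $\gamma t(\Lambda)\neq0$. The flats of $\Lambda$ map to parallel lines in $X_\gamma$. So $\tilde\gamma(\Min\Lambda)$ lies in the closed strip of $\Pi$.

(1) It follows that $y(\Min\Lambda_\Pi)\subset\overline{\mathfrak a}$. Suppose that a geodesic in $\Min\Lambda_\Pi$ starts in $\Pi$ and leaves $\overline\Pi$. After translating it along the flats, its first point on the boundary of $\Pi$ lies in $\widetilde M$. There it is straight, so $y$ leaves $\overline{\mathfrak a}$. This is a contradiction.

(2) Let $\alpha$ be the direction of $H$. The set $y(\Min\Lambda)$ contains $\mathfrak a$, and lies between consecutive hyperplanes in every direction other than $\alpha$. In particular it is bounded. It is invariant under the reflection induced by $\sigma_H$, so it is not contained in $\overline{\mathfrak a}$. Hence $\alpha$ is some $\alpha_i$. By the same argument the set is symmetric in $h_i$, and a bounded set is not symmetric in two parallel hyperplanes.

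(3) Consider the map $\Min\Lambda_i\to X_{\alpha_i}\times\E/\C\alpha_i^\vee$. A generic point of any flat of $\Lambda_i$ lies over no mirror of direction other than $\alpha_i$. So the map is locally isometric near that point. It commutes with the translations along the flats, so it is locally isometric everywhere. Hence it is an isometric embedding. The assertion for prisms follows, since the strips in all directions determine the alcove.

Given two invariant walls with the same puncture, join them by a geodesic in $\Min\Lambda_i$. Then $\tilde\alpha_i$ is constant on it. The distance to the first wall is constant on each flat. Looking at generic points of the flats, we see that its zero set on the geodesic is open and closed. So the two walls share a flat, and they coincide.
\end{proof}

\part{Rigidity}

We state the main theorem in Section \ref{s7} and prove it in Section \ref{s8}. Section \ref{s9} makes it explicit for the simply-laced systems and for those of \cite{FIS}.

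\section{Main theorem}\label{s7}

Let $R$ and $R'$ be elliptic root systems of rank at least two. Primes indicate the objects attached to $R'$. An \textbf{equivalence} is a real affine bijection $\E\to\E'$ which maps the set of mirrors onto the set of mirrors. Let $\Aff(R)$ be the group of self-equivalences.

\begin{thm}\label{main}
{\rm(1)} Every isomorphism $\psi$ between finite index subgroups of $\bA(R)$ and $\bA(R')$ is conjugation by a unique lift $\widetilde M\to\widetilde M'$ of an equivalence.

{\rm(2)} Every equivalence conjugates $W(R)$ onto $W(R')$. Its linear part is $L\otimes\mathsf m$, where $L:V_\R\to V'_\R$ is a similarity and $\mathsf m\in GL_\R(\C)$.
\end{thm}

\begin{cor}\label{out}
{\rm(1)} The groups $\bA(R)$ and $\bA(R')$ are commensurable if and only if they are isomorphic, if and only if there is an equivalence $\E\to\E'$.

{\rm(2)} The abstract commensurator of $\bA(R)$ equals $\Aut\bA(R)$, and
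\[\Out\bA(R)\cong\Aff(R)/W(R).\]

{\rm(3)} The centre of $A(R)$ is the infinite cyclic kernel of $A(R)\to\bA(R)$.
\end{cor}

The corollary is immediate. For (3), uniqueness in the theorem shows that $\bA(R)$ has trivial centre. Rank one must be excluded, because $\bA(R)$ is then virtually free.

\section{Proof of Theorem \ref{main}}\label{s8}

We first restrict $\psi$ to an isomorphism $\Gamma\to\Gamma'$ between finite index subgroups of $P$ and $P'$.

\subsection{Twists}
We use the following consequence of D. Arapura's theorem \cite{Ara}. Let $U$ be a smooth quasi-projective variety, and let $\rho$ map $\pi_1(U)$ onto a non-abelian free group. Then there is a morphism $f$ from $U$ onto a smooth curve $C$ of negative Euler characteristic, with connected general fibre, such that $f^*H^1(C,\C)$ contains all classes factoring through $\rho$.

\begin{lemma}\label{hodge}
If $z\in\Gamma$ is a power of a twist, then $t'(\psi z)=0$.
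\end{lemma}

\begin{proof}
The manifold $U=\widetilde M/\Gamma$ is a finite cover of a Zariski open subset of an abelian variety, so it is quasi-projective. Any direction $\beta_1$ of $R'$ belongs to a triple of distinct directions, which we may scale so that $\beta_1+\beta_2+\beta_3=0$. Let $f_i:U\to C_i$ be attached to $\rho_{\beta_i}\psi$.

These three fibrations are distinct. Otherwise some $(\beta_i,\beta_j)\circ t'\psi$ would factor through $\pi_1(C_i)$, whose abelian subgroups are cyclic. But this map has rank two on the preimage of the lattice of a prism.

Let $N$ be the kernel of $\bigoplus H^1(C_i,\C)\to H^1(U,\C)$. It is a mixed Hodge structure with types among $(1,0)$, $(0,1)$, $(1,1)$. It contains the triple $(\beta_it'\psi)_i$ and its conjugate, so $2h^{1,0}+h^{1,1}\ge2$. The space $F^1N$ consists of triples of logarithmic forms with $\sum f_i^*\eta_i=0$ as a form \cite{Del}. The $df_i$ are generically pairwise independent. So for two non-zero triples, the three ratios $f_i^*(\eta_i'/\eta_i)$ coincide, and hence are constant. Thus $h^{1,0}+h^{1,1}\le1$, and $N$ is pure of weight one.

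Therefore the class $\beta_1t'\psi$ extends to a smooth compactification of $U$. The element $z$ is represented by the boundary of a punctured disc in an algebraic curve in $U$, so it dies in the compactification.
\end{proof}

\subsection{Prisms}

\begin{prop}\label{prisms}
For every prism $\Pi$, there is a prism $\Pi'$ with $\psi\Lambda_\Pi=\Lambda_{\Pi'}$. The facet lattices of $\Pi$ are mapped onto those of $\Pi'$.
\end{prop}

\begin{proof}
Put $\Lambda'=\psi\Lambda_\Pi$ and $\Lambda_i'=\psi\Lambda_i$.

{\bf Step 1}. \emph{$\Lambda'$ is a lattice.} Otherwise it preserves the fixed stratum of an elliptic element, and so commutes with a power $z\ne1$ of a twist. By Lemma \ref{prism} (1), we have $\psi^{-1}z\in\Lambda_\Pi$. This contradicts Lemma \ref{hodge} for $\psi^{-1}$. By Lemma \ref{real} and symmetry, it follows that $R$ and $R'$ have the same rank.

{\bf Step 2}. \emph{$\Lambda'_i$ preserves a wall $H_i$.} Powers of the meridians of two walls adjacent at the $i$-th facet generate a non-abelian free group $C\subset\Gamma$, which commutes with $\Lambda_i$. Let $g\neq1$ be a commutator in $\psi C$. If $\langle g,\Lambda'_i\rangle\cong\Z^l$ has a non-trivial elliptic element, its fixed stratum contains a flat of $\Lambda_i'$. By Lemma \ref{real}, this stratum is a wall, as desired.

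Otherwise apply Proposition \ref{top} to this lattice. Since $t'(g)=0$, the element $g$ translates across some bending hyperplane $\Sigma$, say of direction $\gamma$. So $\rho_\gamma(g)\ne1$, and $\rho_\gamma(\psi C)$ is not abelian. Its centralizer in a free group is trivial, so $\rho_\gamma(\Lambda'_i)=1$. Hence $\Lambda'_i$ preserves $\Sigma$ and its wall.

{\bf Step 3}. \emph{A flat $F$ of $\Lambda'$ is straight.} Let $\beta_i$ be the direction of $H_i$. On each top cell, the complexification of $d\pi$ is an isomorphism $\Lambda'\otimes\C\to V'$. By Proposition \ref{corank}, it maps $\Lambda'_i\otimes\C$ to $\ker\beta_i$. These are $l+1$ real hyperplanes in general position. So $d\pi$ is a complex multiple of one fixed real map. The differentials on adjacent cells agree on a hyperplane, so they are equal. Thus $\pi F$ is a translate of some $\omega'V'_\R$. As this space contains $t'(\Lambda')$, the number $\omega'$ comes from a marking.

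Let $\gamma=0$ be the equation of a mirror, where $\gamma$ is affine and real on $\pi F$. In passing from $\gamma>0$ to $\gamma<0$ inside $F$, the argument of $\gamma$ increases by $k(\gamma)\pi$. The integer $k(\gamma)$ is odd, and $k(-\gamma)=-k(\gamma)$. It is read off from the line $\tilde\gamma(F)$, so it does not depend on the crossing point.

Suppose that three mirrors contain a subspace of codimension two in $\pi F$. By Lemma \ref{dih} (2), there is a transversal vector $y\ne0$ such that $k(\gamma)$ is the sign of $d\gamma(y)$, for all these mirrors with $d\gamma(y)\ne0$. So at most one of them has $|k|>1$, and
\begin{equation}\label{sum}
k(\gamma)=k(\gamma')=\pm1\ \Longrightarrow\ k(\gamma+\gamma')=k(\gamma),
\end{equation}
whenever $\gamma$, $\gamma'$ and $\gamma+\gamma'$ define mirrors of distinct directions.

{\bf Step 4}. Normalize $\gamma$ so that the mirrors of its direction which meet $\pi F$ are $\gamma=n$ $(n\in\Z)$. \emph{The periodic sequence $k_n=k(\gamma-n)$ is constant, equal to $1$ or $-1$.}

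Suppose not. Then the line $\tilde\gamma(F)$ has no distinct parallel. Choose $i$ so that $\beta_i$ is neither parallel nor orthogonal to $\gamma$. Let $\gamma'$ be the reflection of $\gamma$ in the mirror $\pi H_i$, and let $F_0\subset H_i$ be a flat of $\Lambda'_i$. The line $\tilde\gamma(F_0)$ is parallel to $\tilde\gamma(F)$, hence equal to it. Since $\sigma_{H_i}$ fixes $F_0$, it carries this line to $\tilde\gamma'(F_0)$. The latter then has no parallel either, so it equals $\tilde\gamma'(F)$. Therefore $\gamma'$ is real on $\pi F$, and $k(\gamma'-n)=k_n$. The mirror $\pi H_i$ is $\gamma=\gamma'$, and it contains $\{\gamma=\gamma'=n\}$. By Step 3, all $k_n$ are $\pm1$.

Let $c=2\cos\angle(\gamma,\gamma')\in\{1,0,-1\}$ and $d=2-c$. Reflecting $\pi H_i$ in $\gamma=0$ and $\gamma=1$, we see that $\gamma-\gamma'=d$ is a mirror. By \eqref{sum}, if $k_{n+d}\ne k_n$, then $k_{n+d}=k(\gamma-\gamma'-d)$. A periodic sequence cannot change sign in one direction only, so $k_{n+d}=k_n$ for all $n$.

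Hence $d$ is $2$ or $3$, and there is an $n$ with $k_{n-1}=k_{n+1}=-k_n$. For both values of $d$, the equation $\gamma+\gamma'=2n$ defines a mirror. But
\[(\gamma-n)+(\gamma'-n)=(\gamma-n-1)+(\gamma'-n+1),\]
which contradicts \eqref{sum}.

{\bf Step 5}. The mirrors meeting $\pi F$ form an affine reflection arrangement in it. Consider the finite root system at a special point. By \eqref{sum}, the roots with $k=1$ form a closed set containing one root of each opposite pair. So they are the roots positive on some vector $y$ \cite[VI.1.7]{Bou}. For small $\varepsilon>0$, the space $\pi F+\sqrt{-1}\,\varepsilon\omega'y$ meets no mirror. By Step 4, its lifts converge to flats which turn about all walls as $F$ does. So $F$ is such a limit. The approximating flats lie in a prism $\Pi'$, determined by $F$ and $y$. Hence $\Lambda'\subset\Lambda_{\Pi'}$, and equality holds by Lemma \ref{prism} (1). The assertion on facet lattices follows from Step 2 and Lemma \ref{prism} (2).
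\end{proof}

So $\Pi\mapsto\Pi'$ is a bijection. Two prisms whose lattices intersect non-trivially have the same marking. Using chains of neighbours, we see that $\psi$ induces a bijection of the markings.

\subsection{Walls}

\begin{prop}\label{walls}
There is a bijection $H\mapsto H'$ of walls such that $\psi$ maps a non-zero power of $\mu_H$ to a power of $\mu_{H'}$.
\end{prop}

\begin{proof}
Let $g=\psi(\mu_H^k)\neq 1$. Choose a marking, and a prism $\Pi$ to which $H$ is adjacent at the $i$-th facet. Suppose that some $g^a\lambda\ne1$ with $\lambda\in\Lambda'_i$ is elliptic. As in Step 2 above, its fixed set is a wall, so it is a power of a meridian. Lemma \ref{hodge} for $\psi^{-1}$ gives $\lambda=1$, and we are done.

Otherwise $\langle g,\Lambda'_i\rangle$ is a lattice. Let $F$ be one of its flats. It bends, since $t'(g)=0$ by Lemma \ref{hodge}. No $\lambda\in\Lambda'_i$ translates across a bending hyperplane. Indeed, by Proposition \ref{top} it would have a bent axis in some $X_\gamma$, although it preserves the strip of $\Pi'$. So all bending hyperplanes lie in $\Lambda'_i$-invariant walls. By Lemma \ref{prism} (2), these walls lie over a single row, of direction $\beta_i$.

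Thus $\tilde\beta_i(F)$ is the unique axis of $g$ in $X_{\beta_i}$, and it runs along this row. Since $t'(g)=0$, the element $g$ translates $F$ orthogonally to the bending hyperplanes. So it has the same translation length in $X'$ and in $X_{\beta_i}$. It follows that every axis of $g$ in $X'$ projects to a path with velocity in $\R\omega'\beta_i^\vee$, where $\omega'$ is the marking of $\Pi'$. This can happen for at most one marking, and we choose another. By symmetry we obtain a bijection.
\end{proof}

\begin{prop}\label{adj}
Let $H_i$ and $H_j$ be adjacent to $\Pi$ at facets $i\ne j$. Let $S$ be the stratum of codimension two in which they meet along $\overline\Pi$.

{\rm(1)} There is a stratum $S'$ of codimension two such that, for every wall $H\supset S$, it meets $H'$ and $\pi S'\subset\pi H'$.

{\rm(2)} The wall $H_i'$ is adjacent to $\Pi'$ at the $i$-th facet.
\end{prop}

\begin{proof}
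(1) Put $\Lambda_{ij}=\Lambda_i\cap\Lambda_j$. For suitable $k\ne 0$, the subgroup $\langle z_S^k,\Lambda_{ij}\rangle\cong\Z^{l-1}$ of $\Gamma$ preserves every wall $H\supset S$. So its image preserves every $H'$. By Proposition \ref{corank} for $H_i'$ and $H_j'$, and by Lemma \ref{real}, the image is not a lattice.

Let $S'$ be the fixed stratum of a non-trivial elliptic element $\psi(z_S^a\lambda)$ in it. It contains a flat of $\psi\Lambda_{ij}$, so its codimension is at most two. If it were a wall, a power of $z_S^a\lambda$ would be a power of a meridian. Then $\lambda=1$ and $S$ would be a wall, which is absurd. So $S'$ has codimension two, and $\pi S'$ is parallel to the complex span of $t'(\psi\Lambda_{ij})$. This span is parallel to $\pi H'$. A power of $\mu_{H'}$ preserves the convex set $S'$, so it fixes a point of $S'$. This proves (1).

(2) Let $\beta_0,\dots,\beta_l$ be the directions of the facets of $\Pi'$. We may choose $j$ and $H_j$ so that $\beta_j$ is not orthogonal to $\beta_i$. We work in the rank two space $X'(\ker\beta_i\cap\ker\beta_j)$. There $S'$ maps to a point $v$, and $H_i',H'_j$ map into walls $K_i,K_j$ through $v$. A flat in $\Pi'$ maps onto a straight plane. It contains lines $\ell_i,\ell_j$ in the directions $\ker\beta_i,\ker\beta_j$, which we orient so that they make an angle $\vartheta<\pi/2$. The wall $K_i$ contains a parallel of $\ell_i$, since $H'_i$ is $\Lambda_i'$-invariant, and likewise for $j$.

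So the rays from $v$ to the positive ends of $\ell_i$ and $\ell_j$ lie in $K_i$ and $K_j$. Their angle at $v$ is at least the angle between the two complex lines, which is $\vartheta$. This is also the angle at infinity. Hence the rays bound a flat sector \cite[II.9.9]{BH}. It is Lagrangian, because near $v$ it realizes the angle between the complex lines.

We claim that its edge in $K_j$ is straight. Suppose that it is not straight at some point. By Lemma \ref{dih} (1), the local group there has type $A_1\times A_1$, and the sector bends along the perpendicular. As in Proposition \ref{top}, the bending continues along this line until it meets the other edge, obliquely. There the local group is irreducible of rank two, which contradicts Lemma \ref{dih} (1).

The same argument applies to the negative ends. So $v$ lies on a straight line parallel to $\ell_j$. Applying $\tilde\beta_i$, we see that the puncture of $H'_i$ lies in the closed strip of $\Pi'$. By Lemma \ref{prism} (2) and (3), the wall $H_i'$ is adjacent to $\Pi'$.
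\end{proof}

\subsection{Construction of the equivalence}
Fix a marking and its image, with coordinates $(x,y)$ on $\E$ and on $\E'$.

{\bf Step 1}. Let $\Pi_2$ be the neighbour of $\Pi$ between consecutive walls $H,\widehat H$ at the $i$-th facet. By Lemma \ref{prism} (3), the prisms $\Pi'$ and $\Pi_2'$ have distinct strips in $X_{\beta_i}$. By Proposition \ref{adj}, both strips touch the punctures of $H'$ and $\widehat H'$, and so both contain the segment between them. Hence these walls are consecutive, and $\Pi'_2$ is the neighbour of $\Pi'$ between them.

{\bf Step 2}. Let $L:V_\R\to V'_\R$ be the linear map induced by $\psi:\Lambda_\Pi\to\Lambda_{\Pi'}$. Normalize $\beta_i=\alpha_iL^{-1}$, and let $\beta_i(y)=n'_i$ be the facets of the alcove of $\Pi'$. The bijection of adjacent walls at the $i$-th facet is equivariant, and is monotone by Step 1. So it takes the wall $\alpha_i(x)=m$ to the wall $\beta_i(x)=m+c_i$, for a constant $c_i$.

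The $l+1$ affine functions $\alpha_i-n_i$ are linearly independent. So the equations
\[pn_i+\beta_i(x_0)=c_i,\qquad qn_i+\beta_i(y_0)=n'_i\qquad(0\le i\le l)\]
have a unique solution with $p,q\in\R$ and $x_0,y_0\in V'_\R$. Here $q\ne0$, since the facets of an alcove have no common point. The affine bijection
\[f_\Pi(x,y)=(Lx+pLy+x_0,\ qLy+y_0)\]
maps alcove to alcove, and maps $\pi H$ to $\pi H'$ for every $H$ adjacent to $\Pi$.

{\bf Step 3}. We show that $f_\Pi=f_{\Pi_2}$. For $j\ne i$, choose a wall adjacent to $\Pi$ at the $j$-th facet. Let $S$ and $\widehat S$ be the strata in which it meets $H$ and $\widehat H$. Each of them also lies in two walls adjacent to $\Pi_2$. By Proposition \ref{adj} (1), both maps send $\pi S$ to $\pi S'$ and $\pi\widehat S$ to $\pi\widehat S'$. So $\beta_i$ and $\beta_j$ vanish on the values of $f_\Pi-f_{\Pi_2}$ along $\pi S\cup\pi\widehat S$.

The maps $L$ and $L_2$ agree on $\ker\alpha_i$, since the prisms share $\Lambda_i$. Comparing $S$ with $\widehat S$ gives $\beta_j(L-L_2)=0$ for all $j$. So $L=L_2$. The differences of the parameters $p,q,x_0,y_0$ now solve the homogeneous equations of Step 2, so they vanish.

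{\bf Step 4}. Thus $f=f_\Pi$ does not depend on $\Pi$. It maps $\pi H$ to $\pi H'$ for every wall, so it is an equivalence. Choose its lift $\tilde f$ with $\tilde f\Pi=\Pi'$ for one prism. By Step 1, this holds for all prisms of the marking, and so $\tilde fH=H'$ for all walls.

A lift of a self-equivalence which preserves every wall covers the identity. If it also preserves a prism, it is trivial. For $g\in\Gamma$, this applies to $\psi(g)^{-1}\tilde fg\tilde f^{-1}$, so $\psi$ is conjugation by $\tilde f$ on $\Gamma$. It also applies to any lift which centralizes a finite index subgroup of $P'$. This gives the uniqueness of $\tilde f$. For any $g$ in the original domain of $\psi$, the element $\psi(g)^{-1}\tilde fg\tilde f^{-1}$ centralizes a finite index subgroup, so it is trivial too. This proves (1).

Any equivalence conjugates a finite index subgroup of $P$ to one of $P'$. By uniqueness, it has the form found in Step 2. The map $y\mapsto qLy+y_0$ is an isomorphism of affine Coxeter complexes, so it conjugates reflections to reflections. Hence $L$ is a similarity, and $f$ conjugates the reflection in a mirror to the reflection in its image. This proves (2).\qed

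\section{Explicit results}\label{s9}

\subsection{Simply-laced types}

\begin{cor}\label{ADE}
Let $R$ be simply-laced of rank $l\ge2$. Then $\Out A(R)\cong\Out\bA(R)$, and this group is given in the following table.
\end{cor}

\begin{center}\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|}\hline
Type of $R$&$\Out A(R)$\\\hline\hline
$A_l^{(1,1)}$&$(\Z/(l+1))^2\rtimes GL_2(\Z)$\\\hline
$D_4^{(1,1)}$&$(\Z/2)^4\rtimes(\mathfrak S_3\times PGL_2(\Z))$\\\hline
$D_l^{(1,1)}$, $l\ge5$ odd&$(\Z/4)^2\rtimes GL_2(\Z)$\\\hline
$D_l^{(1,1)}$, $l\ge6$ even&$(\Z/2)^4\rtimes(\Z/2\times PGL_2(\Z))$\\\hline
$E_6^{(1,1)}$&$(\Z/3)^2\rtimes GL_2(\Z)$\\\hline
$E_7^{(1,1)}$&$(\Z/2)^2\rtimes PGL_2(\Z)$\\\hline
$E_8^{(1,1)}$&$PGL_2(\Z)$\\\hline
\end{tabular}
\end{center}

\begin{proof}
Let $R_f=R/\rad I$, with weight lattice $P_f$ and root lattice $Q_f$. By Theorem \ref{main} (2),
\[\Aff(R)=P_f^2\rtimes\big((\Aut R_f\times GL_2(\Z))/\langle(-1,-1)\rangle\big).\]
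Dividing by $W(R)=Q_f^2\rtimes W(R_f)$ gives the table for $\bA(R)$.

The group $A(R)$ is generated by mutually conjugate lifts of the $\sigma_H$. Its abelianization is a degree map onto $\Z$, and a generator of the centre has degree $2h>2$, where $h$ is the Coxeter number of $R_f$ (see \cite{Loo,Lek}). So $A(R)$ is the fibre product of $\bA(R)$ and $\Z$ over $\Z/2h$. An automorphism of $\bA(R)$ sends each $\sigma_H$ to some $\sigma_{H'}^{\epsilon}$, where $\epsilon=\pm1$ is the sign of $\det\mathsf m$. So it acts on $\Z/2h$ by $\epsilon$, and it lifts uniquely to $A(R)$. By Corollary \ref{out} (3), every automorphism of $A(R)$ arises in this way.
\end{proof}

\subsection{Systems with non-reduced quotient}
Let $R$ belong to one of the $40$ series of \cite{FIS}, with $l\geq3$. By the root data given there, its mirrors are
\[z_i\pm z_j\in\mathcal L,\qquad z_i\in\mathcal S .\]
Here $\mathcal L\subset\C$ is a discrete subgroup of rank two, and $\mathcal S$ is a union of $\nu(R)$ cosets of $\mathcal L$ in $\frac12\mathcal L$.

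\begin{cor}\label{BC}
For two such systems, the groups $\bA(R)$ and $\bA(R')$ are isomorphic if $l=l'$ and $\nu(R)=\nu(R')$. Otherwise they are not commensurable. In each rank there are exactly four classes, represented as follows.
\end{cor}

\begin{center}\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c||c|c|c|c|}\hline
$\nu(R)$&$1$&$2$&$3$&$4$\\\hline
Type of $R$&$BB_l^{\vee(2)}(1)$&$BCC_l^{(2)}(1)$&$BCC_l^{(1)\ast_0}$&$BCC_l^{(1)}$\\\hline
\end{tabular}
\end{center}

\begin{proof}
A real linear map of $\C$ identifies $\mathcal L$ with $\mathcal L'$. The group $GL(\mathcal L)$ and the translations by $\frac12\mathcal L\cdot(1,\dots,1)$ induce all permutations of the four cosets. So equal values of $l$ and $\nu$ give equivalent arrangements. Conversely, by Theorem \ref{main} (2), an equivalence has linear part $L\otimes\mathsf m$, where we may take $L$ in the Weyl group of $B_l$ because $l\ge3$. Then $\mathsf m\mathcal L=\mathcal L'$, and $\nu$ is preserved. Apply Corollary \ref{out}.
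\end{proof}

\begin{thebibliography}{CHL05}
\bibitem[All13]{All} D. Allcock, Completions, branched covers, Artin groups, and singularity theory, Duke Math. J. {\bf162} (2013).
\bibitem[Ara97]{Ara} D. Arapura, Geometry of cohomology support loci for local systems. I, J. Algebraic Geom. {\bf6} (1997).
\bibitem[Bou81]{Bou} N. Bourbaki, Groupes et alg\`ebres de Lie, Chapitres 4, 5 et 6, Masson, 1981.
\bibitem[Bow95]{Bow} B. H. Bowditch, Notes on locally CAT(1) spaces, in Geometric group theory (Columbus, 1992), de Gruyter, 1995.
\bibitem[Bri99]{Bri} M. R. Bridson, On the semisimplicity of polyhedral isometries, Proc. Amer. Math. Soc. {\bf127} (1999).
\bibitem[BH99]{BH} M. R. Bridson and A. Haefliger, Metric spaces of non-positive curvature, Springer, 1999.
\bibitem[Che05]{Che} I. Cherednik, Double affine Hecke algebras, Cambridge University Press, 2005.
\bibitem[CHL05]{CHL} W. Couwenberg, G. Heckman and E. Looijenga, Geometric structures on the complement of a projective arrangement, Publ. Math. IH\'ES {\bf101} (2005), 69--161.
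\bibitem[Cri05]{Cri} J. Crisp, Automorphisms and abstract commensurators of 2-dimensional Artin groups, Geom. Topol. {\bf9} (2005).
\bibitem[Del71]{Del} P. Deligne, Th\'eorie de Hodge. II, Publ. Math. IH\'ES {\bf40} (1971).
\bibitem[FIS24]{FIS} A. Fialowski, K. Iohara and Y. Saito, Classification of marked elliptic root systems with non-reduced quotient, arXiv preprint, 2024.
\bibitem[GT83]{GT} D. Gilbarg and N. S. Trudinger, Elliptic partial differential equations of second order, 2nd ed., Springer, 1983.
\bibitem[Ham93]{Ham} R. S. Hamilton, The Harnack estimate for the Ricci flow, J. Differential Geom. {\bf37} (1993).
\bibitem[IR26]{IR} B. Ion and E. Roller, The $K(\pi,1)$ conjecture for double affine Artin groups of types $A$ and $C$, arXiv:2612.22192.
\bibitem[IS20]{IS} B. Ion and S. Sahi, Double affine Hecke algebras and congruence groups, Mem. Amer. Math. Soc. {\bf268} (2020), arXiv:1506.06417.
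\bibitem[Iva97]{Iva} N. V. Ivanov, Automorphisms of complexes of curves and of Teichm\"uller spaces, Internat. Math. Res. Notices (1997).
\bibitem[Kid11]{Kid} Y. Kida, Automorphisms of the Torelli complex and the complex of separating curves, J. Math. Soc. Japan {\bf63} (2011), arXiv:0909.4718.
\bibitem[Lek83]{Lek} H. van der Lek, The homotopy type of complex hyperplane complements, thesis, Nijmegen, 1983.
\bibitem[Loo76]{Loo} E. Looijenga, Root systems and elliptic curves, Invent. Math. {\bf38} (1976), 17--32.
\bibitem[PP16]{PP} D. Panov and A. Petrunin, Ramification conjecture in K\"ahler geometry, Compos. Math. {\bf152} (2016).
\bibitem[Sai85]{Sai85} K. Saito, Extended affine root systems. I, Publ. RIMS {\bf21} (1985), 75--179.
\bibitem[Sai90]{Sai90} K. Saito, Extended affine root systems. II, Publ. RIMS {\bf26} (1990), 15--78.
\end{thebibliography}
\end{document}
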